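\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\tG}{\widetilde{\Gamma}}

\title{Constant cycle subvarieties and the splitting of the Bloch-Beilinson filtration of hyper-K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper concerns the Chow groups, taken with $\Q$-coefficients, of a projective hyper-K\"ahler manifold $X$ of dimension $2n$. Beauville \cite{Be} expects their Bloch-Beilinson filtration $F$ to split in a natural way. Voisin \cite{Vo} has proposed to read this splitting off the constant cycle subvarieties of $X$, that is, the subvarieties whose points are all rationally equivalent in $X$. We construct a canonical splitting on the Hodge-theoretic invariants of cycles, and we deduce that her predictions on the position of these subvarieties follow from the general conjectures on algebraic cycles. The only hypothesis on $X$ is $b_2(X)\geq7$, which holds in all known examples.

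\begin{Defi} (Voisin \cite{Vo}) Let $0\leq i\leq n$. The set $S_iX$ consists of the points whose rational equivalence class contains a subvariety of dimension $i$, and $S_i\CH_0(X)$ is the span of these points. The space $C_i(X)\subset\CH_i(X)$ is spanned by the constant cycle subvarieties of dimension $i$. The space $C_{2n-i}(X)\subset\CH^i(X)$ is spanned by the subvarieties of codimension $i$ contained in $S_iX$.
\end{Defi}

By \cite[Theorem 1.3]{Vo}, one has $\dim S_iX\leq 2n-i$, and a subvariety $Z\subset S_iX$ of codimension $i$ in $X$ is coisotropic and rationally fibered into constant cycle subvarieties of dimension $i$. The following statements are Conjectures 3.6, 3.12, 0.8 and 0.4 of \cite{Vo}.

\begin{conj}\label{conj} (Voisin) For $0\leq i\leq n$:

(a) The cycle class map is injective on $C_{2n-i}(X)$.

(b) $C_i(X)\cap F^{2n-2i+1}=0$.

(c) The map $S_i\CH_0(X)\rightarrow\CH_0(X)/F^{2n-2i+1}$ is bijective.

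(d) $\dim S_iX=2n-i$.
\end{conj}

The results obtained so far rest on an explicit geometric model of $X$ or of one of its deformations. They concern Hilbert schemes of $K3$ surfaces and varieties attached to cubic fourfolds \cite{Vo}, generalized Kummer varieties \cite{Lin1}, and moduli spaces of sheaves \cite{SYZ}, \cite{MZ}, \cite{MPP}; see also \cite{Vi}, and \cite{CMP}, \cite{Lin2} for the cases $i=1$ and $i=n$ of (d).

We work with the filtration $F$ defined by Hodge theory, which is recalled in paragraph \ref{secBB}. It exists unconditionally. Its last step $F^\infty$ consists of the cycles whose higher Abel-Jacobi invariants all vanish, and the conjectures of Hodge and Bloch-Beilinson imply that $F^\infty=0$.

\begin{theo}\label{thA} Let $X$ be a projective hyper-K\"ahler manifold of dimension $2n$ with $b_2(X)\geq7$.

(i) Let $R\subset\CH^*(X)$ be the span of the products $D_1\cdots D_k\cdot Z$, where $k\geq0$, the $D_j$ are divisors and $Z\in C_{2n-i}(X)$ for some $i$. Every element of $R$ which is homologous to $0$ belongs to $F^\infty$.

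(ii) If $X$ satisfies the generalized Hodge conjecture, then for $0\leq i\leq n$,
$$C_i(X)\cap F^{2n-2i+1}\subset F^\infty,\qquad S_i\CH_0(X)\cap F^{2n-2i+1}\subset F^\infty.$$
\end{theo}

Thus (a) holds modulo $F^\infty$, and so do (b) and the injectivity in (c) under the generalized Hodge conjecture. The existence statement (d) is not needed for this. Granting the general conjectures for $X\times X$, we obtain the decomposition sought in \cite[Section 3]{Vo}.

\begin{theo}\label{thB} Let $X$ be as above. Assume that $X\times X$ satisfies the generalized Hodge conjecture and that $F^\infty\CH^*(X\times X)=0$. Then $X$ has a canonical Chow-K\"unneth decomposition. The induced gradings $\CH^p=\oplus_s\CH^p(\,\cdot\,)_s$ on $X$ and $X\times X$ split the filtration $F$ and have the following properties.

(i) Intersection with divisors of $X$ preserves the grading, and
$$C_{2n-i}(X)\subset\CH^i(X)_0,\qquad C_i(X)\subset\oplus_{s\leq2n-2i}\CH_i(X)_s.$$

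(ii) One has $S_i\CH_0(X)\subset\oplus_{s\leq2n-2i}\CH_0(X)_s$, with equality if and only if $\dim S_iX=2n-i$. In particular, (c) and (d) are equivalent.

(iii) The diagonal $\Delta_*:\CH_0(X)\rightarrow\CH_0(X\times X)$ preserves the grading.
\end{theo}

Property (iii) is the form of multiplicativity for $0$-cycles considered by Vial \cite{Vi}. Both theorems come from the following unconditional result, whose terms are made precise in paragraphs \ref{secBB} and \ref{secobs}.

\begin{theo}\label{thC} Let $X$ be a projective hyper-K\"ahler manifold with $b_2(X)\geq7$, and let $\pi:\mathcal{X}\rightarrow B$ be a spread of $X$ over $\Qb$. After replacing $B$ by a finite \'etale cover of a dense open set, there is a unique decomposition
$$R\pi_*\Q\cong\oplus_kR^k\pi_*\Q[-k]$$
in the derived category of mixed Hodge modules which is compatible with cup-product by $R^2\pi_*\Q$.
\end{theo}

A priori, such a decomposition meets obstructions in all degrees of the cohomology of $B$. Our main observation is that their coefficients are Lie algebra cohomology groups attached to the Looijenga-Lunts-Verbitsky algebra, and that Kostant's theorem makes these groups vanish except in degrees $1$ and $2$. In these two degrees the cohomology of the moduli space is understood, and the obstructions are supported on Noether-Lefschetz divisors.

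The idea of testing Beauville's conjecture on decompositions of $R\pi_*\Q$ is due to Voisin \cite{Vo2}, who constructed multiplicative decompositions for families of $K3$ surfaces. The joint use of special cycles with coefficients and of the moduli space of hyper-K\"ahler metrics comes from the work of Bergeron and Li \cite{BL} on tautological classes. For Hilbert schemes of $K3$ surfaces, the Looijenga-Lunts-Verbitsky algebra was lifted to Chow groups by other methods in \cite{NOY}.

Let us state clearly what remains open. We prove neither the existence statement (d) nor the vanishing of $F^\infty$. Nor do we prove that the grading is compatible with all products, so we do not control the whole subalgebra generated by the spaces $C_{2n-i}(X)$, as asked in \cite[Conjecture 3.5]{Vo}.

In Section \ref{sec1} we define the obstruction classes. In Section \ref{sec2} we compute them on moduli spaces and prove Theorem \ref{thC}. Section \ref{sec3} applies this to constant cycle subvarieties and proves Theorem \ref{thA}. Theorem \ref{thB} is proved in Section \ref{sec4}.

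\subsection{The Hodge-theoretic filtration}\label{secBB}

We follow \cite{As}, \cite{Le}, \cite{Sa2}; see also \cite{GG}. A {\it spread} of a smooth projective complex variety $Y$ is a smooth projective morphism $\pi:\mathcal{Y}\rightarrow B$ of smooth $\Qb$-varieties, with $B$ irreducible, together with a $\Qb$-embedding $\Qb(B)\subset\C$ and an identification of $Y$ with the corresponding fiber. Finitely many varieties, morphisms and cycles can always be spread over a common base. To {\it refine} $B$ is to replace it by another base dominating it, compatibly with the embeddings in $\C$.

Let $K_Y=R\pi_*\Q$, an object of the derived category of mixed Hodge modules on $B_\C$ \cite{Sa1}, and let $H^k=R^k\pi_*\Q$. A {\it decomposition} of $K_Y$ is an isomorphism $K_Y\cong\oplus H^k[-k]$ inducing the identity on cohomology sheaves. Decompositions exist by Deligne and Saito. For a polarizable variation of Hodge structure $N$, put
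$$\Ext^s(N):=\Hom(\Q,N[s]).$$
These variations form a semisimple category, so the functor $\Ext^s$ is exact. We omit the Tate twists which accompany cycle classes and Gysin maps. The {\it level} of $N$ is the maximum of $|p-q|$ over its nonzero Hodge components.

A cycle $\xi\in\CH^p(Y)$ has a class $\cl(\xi):\Q\rightarrow K_Y[2p]$, well defined up to refining $B$ and compatible with products, pull-backs and push-forwards. Given a decomposition, this class has components
$$\xi_s\in\Ext^s(H^{2p-s}),\qquad s\geq0.$$
By definition, $\xi\in F^s$ if $\xi_j=0$ for $j<s$ after refining $B$, and $\xi\in F^\infty$ if all components vanish. If $\xi\in F^s$, then $\xi_s$ does not depend on the decomposition, and for any correspondence $\Lambda$ one has
\begin{equation}\label{eqfunct}
\Lambda_*\xi\in F^s,\qquad(\Lambda_*\xi)_s=[\Lambda]_*\xi_s.
\end{equation}
The filtration $F$ satisfies the axioms listed in \cite[Section 0.1]{Vo}, except that $F^{p+1}\CH^p=0$ is replaced by $F^{p+1}\CH^p=F^\infty\CH^p$. One has $F^\infty=0$ if the Hodge conjecture holds and if, as conjectured by Bloch and Beilinson, the Abel-Jacobi map is injective for cycles on smooth projective varieties over $\Qb$ (see \cite{Le}, \cite{KL}).

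\section{Cup-product with classes of degree $2$}\label{sec1}

\subsection{A computation of Lie algebra cohomology}

Let $V=H^2(X,\Q)$, with its Beauville-Bogomolov form $q$. For $v\in V$, let $e_v$ be the cup-product with $v$, and let $h$ act on $H^k(X,\Q)$ by $k-2n$. We recall the following results of Looijenga-Lunts \cite{LL} and Verbitsky \cite{Ve1}. If $q(v)\neq0$, then $e_v$ and $h$ are part of an $\mathfrak{sl}_2$-triple $(e_v,h,f_v)$. These triples generate a Lie algebra
$$\mathfrak{g}=\mathfrak{g}_{-2}\oplus\mathfrak{g}_0\oplus\mathfrak{g}_2\cong\mathfrak{so}(V\oplus U),$$
where $U$ is a hyperbolic plane, $\mathfrak{g}_2=\{e_v\}\cong V$ and $\mathfrak{g}_0=\mathfrak{so}(V)\oplus\Q h$. The group $\Spin(V)$ acts on $H^*(X,\Q)$ by ring automorphisms. The operator equal to $p-q$ on $H^{p,q}(X)$ belongs to $\mathfrak{so}(V)_\C$.

Let $E^k$ be the space of endomorphisms of degree $k$ of $H^*(X,\Q)$. For $s>0$, consider the complex
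\begin{equation}\label{eqcomplex}
E^{-s}\stackrel{d}{\longrightarrow}\Hom(V,E^{2-s})\stackrel{d}{\longrightarrow}\Hom({\textstyle\bigwedge^2}V,E^{4-s}),
\end{equation}
$$du(v)=[e_v,u],\qquad d\mu(v\wedge w)=[e_v,\mu(w)]-[e_w,\mu(v)].$$
Denote by $O_s$ its cohomology in the middle, and by $\Sym^k_0V$ the space of traceless symmetric tensors.

\begin{prop}\label{propkostant} (i) If a subspace $T\subset V$ contains a vector of nonzero square, the map $E^{-s}\rightarrow\Hom(T,E^{2-s})$ induced by $d$ is injective for $s>0$.

(ii) One has $O_s=0$ for $s\geq3$. As a representation of $\Spin(V)$, the space $O_2$ is a sum of representations $\Sym^k_0V$. The nontrivial element of the kernel of $\Spin(V)\rightarrow SO(V)$ acts by $-1$ on $O_1$.
\end{prop}

\begin{proof} (i) If $q(v)\neq0$, the operator ${\rm ad}\,e_v$ is part of an $\mathfrak{sl}_2$-triple. It is therefore injective on the eigenspaces of ${\rm ad}\,h$ with negative eigenvalue.

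(ii) The space $O_s$ is the part of $H^1(\mathfrak{g}_2,{\rm End}\,H^*(X,\Q))$ on which $h$ acts by $-s$. Extend scalars to $\C$, and choose the usual coordinates $\epsilon_0,\ldots,\epsilon_r$ on a Cartan subalgebra of $\mathfrak{g}$, with $\epsilon_0(h)=2$ and $\epsilon_j(h)=0$ for $j>0$. Then $\mathfrak{g}_2$ is the nilradical of the maximal parabolic subalgebra attached to the simple root $\alpha=\epsilon_0-\epsilon_1$.

Let $V_\lambda$ be the irreducible representation of $\mathfrak{g}$ with highest weight $\lambda=(\lambda_0,\ldots,\lambda_r)$. By Kostant's theorem \cite{Ko}, $H^1(\mathfrak{g}_2,V_\lambda)$ is the irreducible $\mathfrak{g}_0$-module with highest weight
$$s_\alpha(\lambda+\rho)-\rho=(\lambda_1-1,\,\lambda_0+1,\,\lambda_2,\ldots,\lambda_r).$$
So $h$ acts on it by $2\lambda_1-2$. Now $\lambda_1\geq|\lambda_j|$ for $j\geq2$, and the $\lambda_j$ are either all integers or all half-odd integers. Hence this eigenvalue is negative in only two cases. If $\lambda_1=0$, it is $-2$ and the $\mathfrak{so}(V)$-module is $\Sym_0^{\lambda_0+1}V$. If $\lambda_1=\frac12$, it is $-1$ and all coordinates of the highest weight are half-odd.
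\end{proof}

\subsection{The obstruction classes}\label{secobs}

Let $\pi:\mathcal{X}\rightarrow S$ be a family with fiber $X$, of one of two kinds. It may be a smooth projective family of hyper-K\"ahler manifolds over a smooth complex variety, and then we work with mixed Hodge modules. Or it may be an oriented differentiable fiber bundle whose monodromy acts on cohomology through $\Spin(V)$, and then we work with sheaves. In both cases (\ref{eqcomplex}) defines a split complex on $S$, for whose terms and cohomology we keep the same notation. In the first case, $O_s$ is a variation of Hodge structure of weight $-s$.

Put $K=R\pi_*\Q$. Let $\widehat{A}$ be the component of degree $4n$ of the $\widehat{A}$-class of the relative tangent bundle. Its integral on the fibers is $\chi(X,\mathcal{O}_X)=n+1$, so
$$\varepsilon:K\rightarrow\Q,\qquad\varepsilon=\tfrac{1}{n+1}\,\pi_*(\widehat{A}\cup\,\cdot\,)$$
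is a retraction of the unit $\Q\rightarrow K$. As $H^1=0$, it gives an isomorphism $\tau_{\leq2}K\cong\Q\oplus H^2[-2]$. There is thus a unique morphism
$$\gamma:H^2[-2]\rightarrow K$$
which induces the identity on $H^2$ and satisfies $\varepsilon\circ\gamma=0$. Cup-product with $\gamma$ is a morphism
$$m:H^2[-2]\otimes K\rightarrow K.$$
With respect to a decomposition of $K$, it has components
$$m_s\in\Ext^s(\Hom(H^2,E^{2-s})),\qquad s\geq0,$$
and $m_0=e$ is the cup-product on the fibers. We call the decomposition {\it good} if $m_s=0$ for all $s>0$. This is the compatibility meant in Theorem \ref{thC}.

\begin{prop}\label{propobs} (i) The complex $K$ has decompositions, and at most one of them is good.

(ii) There is a class $\psi_1\in\Ext^1(O_1)$ and, if $\psi_1=0$, a class $\psi_2\in\Ext^2(O_2)$, both compatible with base change and with forgetting the Hodge structure. If they vanish, then for every decomposition and every $s>0$ such that $m_1=\ldots=m_{s-1}=0$, one has $m_s\in d(\Ext^s(E^{-s}))$, and a good decomposition exists.
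\end{prop}

\begin{proof} We obtain a decomposition by a variant of Deligne's argument. It suffices to show that the spectral sequences
$$\Hom(H^j,H^k[p])\Rightarrow\Hom(H^j,K[p+k])$$
degenerate. If their differentials vanish before the $r$-th one, the latter is the composition with a class $\delta\in\Ext^r(E^{1-r})$, namely the image of the identities of the $H^k$. The morphism $m$ is compatible with these spectral sequences, so $\delta$ commutes with $e$. This means $d\delta=0$, and $\delta=0$ by Proposition \ref{propkostant}, (i).

Two decompositions differ by an automorphism $1+u_j+u_{j+1}+\ldots$, with $j\geq1$ and $u_s\in\Ext^s(E^{-s})$. Conjugating by it leaves $m_1,\ldots,m_{j-1}$ unchanged and has the effect
\begin{equation}\label{eqgauge}
m_j\mapsto m_j+du_j.
\end{equation}
As $d$ is injective on $\Ext^j(E^{-j})$, two good decompositions coincide. This proves (i).

The product on $K$ is associative and commutative, so the morphism
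$$m\circ(1\otimes m):H^2[-2]\otimes H^2[-2]\otimes K\rightarrow K$$
is symmetric in the first two factors. If $m_1=\ldots=m_{s-1}=0$, its component in $\Ext^s$ is $e\circ(1\otimes m_s)+m_s\circ(1\otimes e)$, and the symmetry says exactly that $dm_s=0$. Hence $m_s$ has a class in $\Ext^s(O_s)$. By (\ref{eqgauge}), we can make $m_s$ vanish if this class is zero.

Let $\psi_1$ be the class of $m_1$. If it vanishes, let $\psi_2$ be the class of $m_2$ for a decomposition with $m_1=0$. Two such decompositions are related by an automorphism with $u_1=0$, so both classes are independent of the choices, which gives their functoriality. For $s\geq3$ there is no obstruction, as $O_s=0$.
\end{proof}

\section{The obstructions on moduli spaces}\label{sec2}

\subsection{Moduli spaces and their cohomology}

The form $q$ has signature $(3,b)$, with $b=b_2(X)-3\geq4$. Let $l$ be an ample class on $X$ and let $P=l^\perp\subset V$. We use two moduli spaces.

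Let $\mathcal{T}$ be the connected component, determined by $X$, of the Teichm\"uller space of hyper-K\"ahler metrics of volume $1$. Let ${\rm Gr}(V)$ be the contractible manifold of positive $3$-planes in $V_\mathbb{R}$. By \cite{AV1}, \cite{AV2}, the period map gives an identification
\begin{equation}\label{eqteich}
\mathcal{T}={\rm Gr}(V)\setminus\bigcup_{r\in\Phi}{\rm Gr}(r^\perp),
\end{equation}
where $\Phi=-\Phi$ is a monodromy invariant set of primitive integral classes whose squares are negative and bounded. The union is locally finite, and its members have real codimension $3$.

A subgroup of finite index in an arithmetic subgroup of $\Spin(V)$ acts on $H^*(X,\Q)$ by monodromy operators \cite{Ve2}, \cite{So}. As $V$ has Witt index $\geq2$, such a subgroup is a congruence subgroup \cite{Va}. We can thus fix a neat compact open subgroup $\mathcal{U}=\prod_p\mathcal{U}_p$ of $\Spin(V)(\mathbb{A}_f)$ such that
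$$\tG:=\Spin(V)(\Q)\cap\mathcal{U}$$
acts by monodromy operators. The manifold $\mathcal{E}=\tG\backslash\mathcal{T}$ carries a differentiable fiber bundle with fiber $X$ (see \cite{Lo}, \cite{BL}). This is meant in the orbifold sense. The isotropy groups are finite and act trivially on cohomology, so they play no role with $\Q$-coefficients.

Next let $\Gamma=\tG\cap\Spin(P)$, let $\Omega$ be the Hermitian symmetric domain of $P$, and let $\Sh=\Gamma\backslash\Omega$. Sending a period $\sigma$ to the span of ${\rm Re}\,\sigma$, ${\rm Im}\,\sigma$ and $l$ defines a map $\Sh\rightarrow\tG\backslash{\rm Gr}(V)$. The inverse image of $\mathcal{E}$ is a Zariski open set $M\subset\Sh$. By the Torelli theorem \cite{Ve2}, \cite{Lo}, it is the coarse moduli space of deformations of $(X,l)$ with level structure $\Gamma$.

To have an algebraic family, take the Hilbert scheme of the deformations of $(X,l)$ embedded by a fixed large multiple of $l$, and let $\mathcal{H}$ be its connected finite \'etale cover with monodromy group $\Gamma$. It is smooth and defined over $\Qb$. The period map $\mathcal{H}_\C\rightarrow M$ is the quotient by an action of a projective linear group with finite stabilizers. This group has no rational cohomology in degrees $1$ and $2$, so for any local system $N$ on $M$,
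\begin{equation}\label{eqHM}
H^j(M,N)=H^j(\mathcal{H}_\C,N),\qquad j\leq2.
\end{equation}
By Yau's theorem, the family over $\mathcal{H}_\C$ is, as a fiber bundle, pulled back from $\mathcal{E}$. The variations $O_s$ on $\mathcal{H}_\C$ are pulled back from the variations on $\Sh$ attached to the representations $O_s$ of $\Spin(P)$.

We need two results on the cohomology of arithmetic groups. The first is a special case of the theorem of Li and Sun \cite{LS}, by which the cohomology of a congruence subgroup of a simple group agrees with the continuous cohomology of the Lie group in degrees smaller than the real rank.

\begin{theo}\label{thLS} For finite-dimensional algebraic representations $N$ of $\Spin(P)$ and $N'$ of $\Spin(V)$, one has $H^1(\Gamma,N)=0$ and $H^1(\tG,N')=H^2(\tG,N')=0$.
\end{theo}

For the second, let $\Gamma'\subset SO(P)$ be a torsion-free congruence subgroup preserving $\Omega$. A vector $r\in P$ of negative square defines a {\it special divisor} $\iota:D\rightarrow\Gamma'\backslash\Omega$, where $D$ is the quotient of $\Omega\cap r^\perp$ by the stabilizer of $r$. The map $\iota$ is finite and unramified, and its normal bundle is the dual of the Hodge line bundle.

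\begin{theo}\label{thBL} (Bergeron-Li \cite[Section 6]{BL}, after \cite{BMM}, \cite{BLMM}) Let $b\geq4$ and $N=\Sym^j_0P$, with $j\geq0$. Every Hodge class in $H^2(\Gamma'\backslash\Omega,N)$ is a linear combination of classes $\iota_*v$, where $\iota$ is a special divisor and $v$ is a flat section of $\iota^*N$.
\end{theo}

The result quoted concerns $L^2$-classes of type $(1,1)$. In degree $2$, ordinary and $L^2$-cohomology agree, because the Baily-Borel boundary has codimension $\geq3$. For $j>0$ all classes of degree $2$ have type $(1,1)$, by the Vogan-Zuckerman classification. Note that the sections $v$ are invariant under $\mathfrak{so}(P\cap r^\perp)$, hence are Hodge classes.

\subsection{Vanishing of the obstructions}

The image of $\Gamma$ need not be a congruence subgroup of $SO(P)$, so we first have to enlarge it. Let $\mathcal{Z}=\prod_p\{\pm1\}$ be the kernel of $\Spin(V)(\mathbb{A}_f)\rightarrow SO(V)(\mathbb{A}_f)$, and put
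$$\tG^+=\Spin(V)(\Q)\cap\mathcal{U}\mathcal{Z},\qquad\Gamma^+=\tG^+\cap\Spin(P),\qquad\Sh^+=\Gamma^+\backslash\Omega.$$
These groups contain $\tG$ and $\Gamma$ as normal subgroups of finite index.

The image of $\Gamma^+$ is a torsion-free congruence subgroup of $SO(P)$. Indeed, fix a sufficiently large finite set of primes. Let $g\in SO(P)(\Q)$ preserve $\Omega$, lie in the image of $\mathcal{U}_p\cap\Spin(P)$ at these primes, and be integral at the others. Its spinor norm is positive and has even valuation everywhere, hence is a square. So $g$ lifts to $\Spin(P)(\Q)$, and the lift belongs to $\mathcal{U}\mathcal{Z}$.

\begin{lemm}\label{leE} For the fiber bundle over $\mathcal{E}$, one has $\psi_1=0$. The group $\tG^+$ preserves $\mathcal{T}$ and acts trivially on $H^2(\mathcal{E},O_2)$. In particular it fixes $\psi_2$.
\end{lemm}

\begin{proof} By (\ref{eqteich}), $\mathcal{T}$ is simply connected, and evaluation on the spheres linking the submanifolds ${\rm Gr}(r^\perp)$ identifies $H^2(\mathcal{T},\Q)$ with the space of odd functions on $\Phi$. Theorem \ref{thLS} and the Hochschild-Serre spectral sequence give $H^1(\mathcal{E},O_1)=0$, and embed $H^2(\mathcal{E},O_2)$ in the space of $\tG$-equivariant maps $v:\Phi\rightarrow O_2$.

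Let $r\in\Phi$ and $g\in\tG^+$, say $g\in\mathcal{U}z$ with $z\in\mathcal{Z}$. The group $\Spin(r^\perp)(\mathbb{A}_f)$ contains $z$. By strong approximation, there is $g'\in\Spin(r^\perp)(\Q)\cap\mathcal{U}z$. Then $g=g_0g'$ with $g_0\in\tG$, so $gr=g_0r\in\Phi$. This shows that $\tG^+$ preserves $\mathcal{T}$.

If $v$ is $\tG$-equivariant, $v(r)$ is fixed by the stabilizer of $r$ in $\tG$. This stabilizer is Zariski dense in $\Spin(r^\perp)$, so $g'$ fixes $v(r)$. Hence $v(gr)=g_0v(r)=gv(r)$, and $v$ is $\tG^+$-equivariant.
\end{proof}

\begin{lemm}\label{leH} For the family over $\mathcal{H}_\C$, in the category of mixed Hodge modules, one has $\psi_1=0$, and $\psi_2$ is the pull-back of a finite sum of classes $\iota_*v\in\Ext^2(O_2)$ attached to special divisors of $\Sh^+$.
\end{lemm}

\begin{proof} By (\ref{eqHM}), for $s=1,2$ the group $\Ext^s(O_s)$ on $\mathcal{H}_\C$ lies in an exact sequence
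$$0\rightarrow\Ext^1_{\rm MHS}(\Q,H^{s-1}(M,O_s))\rightarrow\Ext^s(O_s)\rightarrow\Hom_{\rm MHS}(\Q,H^s(M,O_s))\rightarrow0,$$
where MHS is the category of graded-polarizable mixed Hodge structures. Let $\partial=\Sh\setminus M$. By Theorem \ref{thLS}, $H^1(M,O_s)$ injects into $H^2_\partial(\Sh,O_s)$, which is pure of weight $2-s$.

For $s=1$, the right hand term therefore vanishes. So does the left hand term, since $\Gamma$ is Zariski dense in $\Spin(P)$, which has no invariants in $O_1$ by Proposition \ref{propkostant}, (ii). Hence $\psi_1=0$.

For $s=2$, the left hand term vanishes because $H^1(M,O_2)$ is pure of weight $0$. So $\psi_2$ is determined by its image in $H^2(M,O_2)$, which is a Hodge class of weight $0$. This class is pulled back from $\mathcal{E}$, hence is invariant under $\Gamma^+$ by Lemma \ref{leE}. The group $H^2(\Sh,O_2)$ has weights $\geq0$ and $H^3_\partial(\Sh,O_2)$ has weights $\geq1$, so the class extends to a Hodge class on $\Sh$. Averaging under $\Gamma^+/\Gamma$, we may assume that the extension comes from $\Sh^+$.

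Finally, $\Sym^k_0V$ restricts to $\oplus_{j\leq k}\Sym^j_0P$. By Proposition \ref{propkostant}, (ii), Theorem \ref{thBL} applies to $O_2$ and gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}] After passing to a finite \'etale cover of a dense open set of $B$, the family $\mathcal{X}$ is pulled back from $\mathcal{H}$. Let $\phi:B_\C\rightarrow\Sh^+$ be the period map. By Proposition \ref{propobs} and Lemma \ref{leH}, it suffices to make each class $\phi^*\iota_*v$ vanish, using only open sets defined over $\Qb$.

The scheme $B'=B_\C\times_{\Sh^+}D$ is finite and unramified over $B_\C$. Its components which do not dominate $B_\C$ map to Noether-Lefschetz loci. These loci are images of components of the relative Picard scheme of $\mathcal{X}/B$, so they are defined over $\Qb$ and we may remove them. Then $B'$ is \'etale over $B_\C$, and after a finite \'etale cover of $B$ it is a disjoint union of copies of $B_\C$, possibly empty.

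By the self-intersection formula, each copy contributes to $\phi^*\iota_*v$ the product of $v$ and the first Chern class of the normal bundle of $\iota$. The pull-back of this bundle is dual to $\pi_*\Omega^2_{\mathcal{X}/B}$, which is trivial on a dense open set of $B$.
\end{proof}

\section{Constant cycle subvarieties and coisotropic subvarieties}\label{sec3}

From now on, $K=K_X$ carries the good decomposition of Theorem \ref{thC}, and we refine $B$ whenever necessary. In particular, all divisors of $X$ extend over $B$. Let $T\subset H^2$ be the orthogonal complement of their classes. Its fiber at $X$ is the transcendental part of $H^2(X,\Q)$, which contains no nonzero Hodge class.

We call a morphism $K\rightarrow K[j]$ or $\Q\rightarrow K[j]$ {\it pure} if its components in $\Ext^s$ vanish for $s>0$. A composite of pure morphisms is pure. If $\cl(\xi)$ is pure and $\xi$ is homologous to $0$, then $\xi\in F^\infty$.

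\begin{lemm}\label{lediv} Cup-product with the class of a divisor $D$ is pure.
\end{lemm}

\begin{proof} The morphism $\cl(D):\Q[-2]\rightarrow K$ factors through $\tau_{\leq2}K=\Q\oplus H^2[-2]$. Its first component is $\varepsilon\circ\cl(D)$. This is the class of the divisor $\frac{1}{n+1}\pi_*(\widehat{A}\cdot D)$ of $B$, which is defined over $\Qb$ and vanishes after shrinking $B$. Thus $\cl(D)=\gamma\circ[D]$, and the lemma follows since $m=m_0$.
\end{proof}

The geometry of rational equivalence enters through the following refinement of Mumford's theorem.

\begin{lemm}\label{leBS} Let $Y$ be smooth and projective, and let $a,a':Y\rightarrow X$ be morphisms such that $a(y)$ and $a'(y)$ are rationally equivalent for general $y\in Y$. Then
$$a^*\gamma={a'}^*\gamma:T[-2]\rightarrow K_Y.$$
\end{lemm}

\begin{proof} By the argument of Bloch and Srinivas \cite{BS}, the difference of the graphs of $a$ and $a'$ is rationally equivalent to a cycle supported on $D\times X$, for a divisor $D\subset Y$. So $a^*-{a'}^*$ factors through the Gysin morphism $K_{\widetilde{D}}[-2]\rightarrow K_Y$, where $\widetilde{D}$ is a desingularization of $D$. But
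$$\Hom(T[-2],K_{\widetilde{D}}[-2])=\Hom(T,H^0(\widetilde{D}))=0,$$
as $T$ has no quotient of Tate type.
\end{proof}

\begin{prop}\label{proplag} Let $Y,a,a'$ be as in Lemma \ref{leBS}, with $\dim Y=2n$. Then $u:=a_*{a'}^*:K\rightarrow K$ is pure.
\end{prop}

\begin{proof} By Lemma \ref{leBS} and the projection formula, $u$ commutes with the restriction of $m$ to $T[-2]\otimes K$. As $m=m_0$, each component $u_s\in\Ext^s(E^{-s})$ commutes with it separately. So $u_s$ is annihilated by the map $E^{-s}\rightarrow\Hom(T,E^{2-s})$. For $s>0$ this map is injective by Proposition \ref{propkostant}, (i), and $u_s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}, (i)] Let $Z\subset S_iX$ be a subvariety of codimension $i$ in $X$. By \cite[Theorem 1.3]{Vo}, a desingularization $\widetilde{Z}$ has a morphism onto a variety $Z'$ of dimension $2n-2i$, whose general fiber is irreducible and maps to a constant cycle subvariety of dimension $i$. Let $Y$ be a desingularization of the component of $\widetilde{Z}\times_{Z'}\widetilde{Z}$ dominating $Z'$, and let $a,a':Y\rightarrow X$ be the two projections. Then $\dim Y=2n$ and Proposition \ref{proplag} applies.

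The cycle $a_*{a'}^*l^i$ has dimension $2n-i$ and is supported on $Z$, so
$$a_*{a'}^*l^i=\delta\,Z\quad{\rm in}\ \CH^i(X),$$
where $\delta>0$ is the degree of a general fiber. The class of $X$ is pure. By Lemma \ref{lediv} and Proposition \ref{proplag}, so are the classes of $l^i$, of $Z$, and of all elements of $R$.
\end{proof}

We now turn to arbitrary constant cycle subvarieties, which need not sweep out a coisotropic subvariety.

\begin{prop}\label{proplevel} Let $\xi$ belong to $C_i(X)$ or to $S_i\CH_0(X)$. Then each component $\xi_s$ lies in $\Ext^s(N)$, for a subvariation $N\subset H^*$ of level $\leq2n-2i$.
\end{prop}

\begin{proof} Put $c=2n-2i$. Let $\mathfrak{g}_T\cong\mathfrak{so}(T\oplus U)$ be the subalgebra of $\mathfrak{g}$ generated by the triples $(e_v,h,f_v)$ with $v\in T$. It is semisimple, since $\dim T\geq2$. Write
$$H^*(X,\Q)=H'\oplus H'',$$
where $H'$ is the sum of the simple $\mathfrak{g}_T$-submodules on which all eigenvalues of $h$ are $\leq c$, and $H''$ is the sum of the others. The monodromy over $B$ normalizes $\mathfrak{g}_T$ and fixes $h$, and on every fiber the operator $p-q$ belongs to $\mathfrak{so}(T)_\C$. So $H'$ and $H''$ are graded subvariations of Hodge structure. They have two properties.

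First, $H'$ has level $\leq c$. Indeed, $p-q$ and $h$ are conjugate in $\mathfrak{so}(T\oplus U)_\C$, as both are semisimple with eigenvalues $2,-2,0,\ldots,0$ on $T\oplus U$. They therefore have the same eigenvalues on $H'$.

Second, the map $e:H''\rightarrow\Hom(T,H'')$ is injective in degrees $\leq2n+c$. Indeed, the operators $e_v$, $v\in T$, form the nilradical of the parabolic subalgebra of $\mathfrak{g}_T$ defined by $h$. On a simple module, their common kernel is the eigenspace of the largest eigenvalue of $h$.

Let $W\subset X$ be a constant cycle subvariety of dimension $i$, and let $x\in W$. Put $z=x^*\gamma:T[-2]\rightarrow\Q$. Apply Lemma \ref{leBS} to a desingularization $Y$ of $W$, to its natural map to $X$ and to the constant map with value $x$. With the projection formula, we get
$$m\circ(1\otimes\cl(W))=\cl(W)\circ z:T[-2]\rightarrow K[2n+c].$$
As $m=m_0$, the components $W_s\in\Ext^s(H^{2n+c-s})$ satisfy
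\begin{equation}\label{eqeigen}
e(W_s)=z\cdot W_{s-2}.
\end{equation}
The same relations hold for their projections $W''_s$ to $H''$. If these were not all zero, the first nonzero one would be annihilated by $e$, by (\ref{eqeigen}). This contradicts the second property. So $W_s\in\Ext^s(H')$ for all $s$, which proves the statement for $C_i(X)$.

Finally, a point of $S_iX$ is rationally equivalent to a multiple of $l^i\cdot W$, for some $W$ as above. By Lemma \ref{lediv}, its components lie in $\Ext^s(l^iH')$, and $l^iH'$ has level $\leq c$.
\end{proof}

The generalized Hodge conjecture is used through the following standard consequence.

\begin{lemm}\label{leGHC} Let $Y$ be a smooth projective variety satisfying the generalized Hodge conjecture. Let $\xi\in F^s\CH^p(Y)$, and assume that $\xi_s\in\Ext^s(N)$ for a subvariation $N\subset H^{2p-s}$ of level $<s$. Then $\xi\in F^{s+1}$.
\end{lemm}

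\begin{proof} Let $k=\dim Y$. Choose a sub-Hodge structure $N'\subset H^{2k-2p+s}(Y,\Q)$ which is Poincar\'e dual to the fiber of $N$. By parity its level is $\leq s-2$, so its Hodge coniveau is $\geq k-p+1$. By assumption, $N'\subset{\rm Im}\,j_*$ for a morphism $j:Y'\rightarrow Y$, where $Y'$ is smooth projective of dimension $\leq p-1$, possibly disconnected. Then $j^*$ is injective on $N$, hence on $\Ext^s(N)$. But $j^*\xi\in\CH^p(Y')=0$, so $\xi_s=0$ by (\ref{eqfunct}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}, (ii)] Let $\xi$ belong to $C_i(X)$ or to $S_i\CH_0(X)$. If $\xi\in F^s$ with $s>2n-2i$, then $\xi\in F^{s+1}$ by Proposition \ref{proplevel} and Lemma \ref{leGHC}. We conclude by induction on $s$.
\end{proof}

\section{The decomposition of the Chow groups}\label{sec4}

\begin{prop}\label{propalg} If $X$ satisfies the Lefschetz standard conjecture, the projectors of the good decomposition of $K$ are classes of cycles $\pi_k\in\CH^{2n}(X\times X)$.
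\end{prop}

\begin{proof} Under this hypothesis the K\"unneth projectors of $X$ are algebraic, and the homological motives generated by $X$ form a semisimple category \cite{Kl}, \cite{Ja}. Let $A\subset{\rm End}(K)$ be the image of $\CH^{2n}(X\times X)$. The kernel of its action on cohomology is nilpotent, so the K\"unneth projectors lift to orthogonal idempotents of $A$ with sum $1$. They define a decomposition of $K$. Call such a decomposition algebraic.

For an algebraic decomposition, $\gamma$ is obtained from the projector of degree $2$ by subtracting its composite with $\varepsilon$, and $\varepsilon$ is algebraic. So each $m_s$ is the class of a cycle in $F^s\CH(X^3)$.

Suppose that $m_1=\ldots=m_{s-1}=0$. By Proposition \ref{propobs}, $m_s=-du_s$ for some $u_s\in\Ext^s(E^{-s})$. The injection $d:E^{-s}\rightarrow\Hom(H^2,E^{2-s})$ is a morphism of homological motives, so it has a left inverse induced by a correspondence $\Lambda$ from $X^3$ to $X^2$. By (\ref{eqfunct}), the element $u=-\Lambda_*m_s$ of $A$ lies in $F^s$ and has $s$-th component $u_s$. By (\ref{eqgauge}), conjugation by $1+u$ gives an algebraic decomposition with $m_1=\ldots=m_s=0$. After finitely many steps we reach the good decomposition.
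\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}] The hypotheses on $X\times X$ imply the same hypotheses on $X$, as well as the Lefschetz standard conjecture for $X$. As $F^\infty=0$, the cycles $\pi_k$ of Proposition \ref{propalg} are unique and form a Chow-K\"unneth decomposition. Put $\CH^p(X)_s=(\pi_{2p-s})_*\CH^p(X)$, and use the products $\pi_k\times\pi_{k'}$ on $X\times X$. In both cases, the piece of index $s$ consists of the cycles whose class has only an $s$-th component, so the grading splits $F$. Lemma \ref{leGHC} now reads:

\smallskip
(*) {\it If $\xi$ lies in the piece of index $s$ and $\xi_s\in\Ext^s(N)$, with $N$ of level $<s$, then $\xi=0$.}
\smallskip

(i) The first two assertions follow from Lemma \ref{lediv} and from the purity of the classes in $R$. The third follows from Proposition \ref{proplevel} and (*), and so does the inclusion in (ii).

(ii) Assume that $S_iX$ contains a subvariety $Z$ of codimension $i$ in $X$. The symplectic form $\sigma$ has generic rank $2n-2i$ on $Z$, so $[Z]\cup\sigma^k\neq0$ for $k\leq n-i$, by the Hodge-Riemann relations on a desingularization of $Z$. By duality, for $s\leq2n-2i$ the cokernel of
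$$[Z]\cup:H^{4n-2i-s}(X,\Q)\rightarrow H^{4n-s}(X,\Q)$$
has level $<s$. By semisimplicity, there is a correspondence $\Lambda$ such that $[Z]\cup\Lambda_*$ is a projector of $H^{4n-s}(X,\Q)$ onto the image of this map. If $\xi\in F^s\CH_0(X)$, then $\xi-Z\cdot\Lambda_*\xi\in F^{s+1}$ by Lemma \ref{leGHC}, while $Z\cdot\Lambda_*\xi\in S_i\CH_0(X)$. By induction on $s$,
$$\CH_0(X)=S_i\CH_0(X)+F^{2n-2i+1}\CH_0(X),$$
as in \cite[Lemma 3.9]{Vo}. Hence the inclusion in (ii) is an equality.

Conversely, assume that it is an equality. Then for every $x\in X$, the cycle $(\pi_{2n+2i})_*x$ is supported on $S_iX$, which is a countable union of closed algebraic subsets. By a Baire argument and \cite{BS}, $\pi_{2n+2i}$ is the sum of a cycle supported on $X\times Y$, with $Y\subset S_iX$ closed algebraic, and of a cycle supported on $D\times X$, with $D$ a divisor. As $\pi_{2n+2i}^*$ fixes $\sigma^{n-i}$, this form does not vanish on some component $Y_0$ of $Y$.

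We finish as in the proof of \cite[Theorem 1.3]{Vo}. Over a generically finite cover of $Y_0$, choose a family of $i$-dimensional subvarieties contained in the rational equivalence classes of the corresponding points. Let $Z\subset S_iX$ be the variety they sweep out. By Mumford's theorem, the two pull-backs of $\sigma$ to the total space of the family, from $Z$ and from $Y_0$, are equal. So at a general point, $\sigma_{\mid Z}$ has rank $\geq2n-2i$ and a kernel of dimension $\geq i$. Hence $\dim Z\geq2n-i$.

(iii) Let $\xi\in\CH_0(X)_s$ and let $\eta$ be the piece of index $t\neq s$ of $\Delta_*\xi$. Let $N\subset H^{8n-t}(X\times X)$ be the common kernel of the pairings with $T^{\otimes j}\otimes T^{\otimes k}$, for $2j+2k=t$. The holomorphic $t$-forms on $X\times X$ are spanned by the forms $\sigma^j\otimes\sigma^k$, so $N$ has level $<t$. The projection formula gives an equality of morphisms $T^{\otimes(j+k)}[-t]\rightarrow\Q$,
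$$\int_{X\times X}(\gamma^j\otimes\gamma^k)\cup\cl(\Delta_*\xi)=\int_X\gamma^{j+k}\cup\cl(\xi).$$
As $m=m_0$, the left hand side is the pairing of $\eta_t$ with $T^{\otimes j}\otimes T^{\otimes k}$, and the right hand side involves only $\xi_t=0$. So $\eta_t\in\Ext^t(N)$, and $\eta=0$ by (*).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AV1} E. Amerik, M. Verbitsky. Teichm\"uller space for hyperk\"ahler and symplectic structures, J. Geom. Phys. 97 (2015).
\bibitem{AV2} E. Amerik, M. Verbitsky. Morrison-Kawamata cone conjecture for hyperk\"ahler manifolds, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
\bibitem{As} M. Asakura. Motives and algebraic de Rham cohomology, in {\it The arithmetic and geometry of algebraic cycles}, CRM Proc. Lecture Notes 24 (2000).
\bibitem{Be} A. Beauville. On the splitting of the Bloch-Beilinson filtration, in {\it Algebraic cycles and motives}, London Math. Soc. Lecture Note Ser. 344 (2007).
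\bibitem{BL} N. Bergeron, Z. Li. Tautological classes on moduli spaces of hyper-K\"ahler manifolds, Duke Math. J. 168 (2019).
\bibitem{BLMM} N. Bergeron, Z. Li, J. Millson, C. Moeglin. The Noether-Lefschetz conjecture and generalizations, Invent. Math. 208 (2017).
\bibitem{BMM} N. Bergeron, J. Millson, C. Moeglin. Hodge type theorems for arithmetic manifolds associated to orthogonal groups, Int. Math. Res. Not. (2017).
\bibitem{BS} S. Bloch, V. Srinivas. Remarks on correspondences and algebraic cycles, Amer. J. Math. 105 (1983).
\bibitem{CMP} F. Charles, G. Mongardi, G. Pacienza. Families of rational curves on holomorphic symplectic varieties and applications to $0$-cycles, Compos. Math. 160 (2024).
\bibitem{GG} M. Green, P. Griffiths. Hodge-theoretic invariants for algebraic cycles, Int. Math. Res. Not. (2003).
\bibitem{Ja} U. Jannsen. Motives, numerical equivalence, and semi-simplicity, Invent. Math. 107 (1992).
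\bibitem{KL} M. Kerr, J. Lewis. The Abel-Jacobi map for higher Chow groups, II, Invent. Math. 170 (2007).
\bibitem{Kl} S. Kleiman. The standard conjectures, in {\it Motives}, Proc. Sympos. Pure Math. 55 (1994).
\bibitem{Ko} B. Kostant. Lie algebra cohomology and the generalized Borel-Weil theorem, Ann. of Math. 74 (1961).
\bibitem{Le} J. Lewis. A filtration on the Chow groups of a complex projective variety, Compositio Math. 128 (2001).
\bibitem{LS} J.-S. Li, B. Sun. Low degree cohomologies of congruence groups, Sci. China Math. 62 (2019).
\bibitem{Lin1} H.-Y. Lin. On the Chow group of zero-cycles of a generalized Kummer variety, Adv. Math. 298 (2016).
\bibitem{Lin2} H.-Y. Lin. Lagrangian constant cycle subvarieties in Lagrangian fibrations, Int. Math. Res. Not. (2020).
\bibitem{Lo} E. Looijenga. Teichm\"uller spaces and Torelli theorems for hyperk\"ahler manifolds, Math. Z. 298 (2021).
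\bibitem{LL} E. Looijenga, V. Lunts. A Lie algebra attached to a projective variety, Invent. Math. 129 (1997).
\bibitem{MZ} A. Marian, X. Zhao. On the group of zero-cycles of holomorphic symplectic varieties, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem{MPP} G. Mongardi, G. Pacienza, L. Pertusi. $0$-cycles and sheaves on abelian surfaces, arXiv:2607.16364.
\bibitem{NOY} A. Negu\c{t}, G. Oberdieck, Q. Yin. Motivic decompositions for the Hilbert scheme of points of a $K3$ surface, J. Reine Angew. Math. 778 (2021).
\bibitem{Sa1} M. Saito. Mixed Hodge modules, Publ. Res. Inst. Math. Sci. 26 (1990).
\bibitem{Sa2} M. Saito. Arithmetic mixed sheaves, Invent. Math. 144 (2001).
\bibitem{SYZ} J. Shen, Q. Yin, X. Zhao. Derived categories of $K3$ surfaces, O'Grady's filtration, and zero-cycles on holomorphic symplectic varieties, Compos. Math. 156 (2020).
\bibitem{So} A. Soldatenkov. Limit mixed Hodge structures of hyperk\"ahler manifolds, Mosc. Math. J. 20 (2020).
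\bibitem{Va} L. Vaserstein. The structure of classical arithmetic groups of rank greater than $1$, Mat. Sb. 91 (1973).
\bibitem{Ve1} M. Verbitsky. Cohomology of compact hyperk\"ahler manifolds and its applications, Geom. Funct. Anal. 6 (1996).
\bibitem{Ve2} M. Verbitsky. Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds, Duke Math. J. 162 (2013); errata, ibid. 169 (2020).
\bibitem{Vi} Ch. Vial. On the birational motive of hyper-K\"ahler varieties, J. Math. Pures Appl. 163 (2022).
\bibitem{Vo2} C. Voisin. Chow rings and decomposition theorems for families of $K3$ surfaces and Calabi-Yau hypersurfaces, Geom. Topol. 16 (2012).
\bibitem{Vo} C. Voisin. Remarks and questions on coisotropic subvarieties and $0$-cycles of hyper-K\"ahler varieties, in {\it $K3$ surfaces and their moduli}, Progr. Math. 315 (2016). Numbering as in the arXiv version.
\end{thebibliography}

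\end{document}
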